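# Every polygon is illuminated by an arbitrarily small lamp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study illumination in polygons and flat surfaces with no assumption on the angles. From *every* point, almost every ray meets any prescribed nondegenerate continuum. Hence a lamp of any positive size, placed anywhere, lights the whole room, and the dark set of every point source is totally disconnected. We deduce the conjecture of O'Rourke and Petrovici that finitely many disjoint segment mirrors cannot trap the light of a point source. We also show that the pairs of points which do not illuminate each other form a set of Hausdorff dimension at most 2. For flat surfaces this bound is sharp.

## 1. Introduction

A *room* is a bounded connected open subset of the plane whose boundary is a finite union of segments. Holes and slits are allowed. Light reflects at the walls and is absorbed at the corners.

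A *flat surface* is a closed connected oriented surface $M$ with a Euclidean metric and a finite nonempty set $\Sigma$ of cone points, called *vertices*. The cone angles are arbitrary, and $2\pi$ is allowed. Put $M^\circ=M\setminus\Sigma$. A *geodesic* is a straight segment with interior in $M^\circ$, so a ray stops if it reaches a vertex. The double of a room is a flat surface whose geodesics project to the light rays.

The *dark set* $D(p)$ consists of the points $q\ne p$ that lie on no ray from $p$.

### Previous results

The illumination problem is attributed to Straus and was published for polygons by Klee [K]. In the curved room of L. and R. Penrose [PP], a small lamp leaves an open region dark wherever it is placed. Tokarsky [T] found polygons with dark pairs of points; see [dWT] for recent examples.

The general positive results concern rational angles. Hubert, Schmoll and Troubetzkoy [HST] proved that $D(p)$ is finite on Veech surfaces. They conjectured the same for all rational polygons, and ended by asking what can be said for irrational ones. Lelièvre, Monteil and Weiss [LMW] proved the conjecture, and Wolecki [W] showed that a rational polygon has only finitely many dark pairs. These proofs use the $\mathrm{SL}_2(\mathbb R)$-action on moduli spaces of translation surfaces, which is unavailable for irrational angles.

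For irrational angles, ergodicity is known for a dense $G_\delta$ set of polygons [KMS], and was recently proved for every irrational triangle [OAI]. Ergodicity concerns almost every initial vector. It says nothing about the rays from a given point, which form a null set. To my knowledge it was not known whether a point source in a polygon can leave an open set dark.

In a related problem, O'Rourke and Petrovici [OP] conjectured that no finite family of disjoint segment mirrors traps all the light from a point source. Milovich [Mi] treated rational angles. Mitchell, Simon and Zhao [MSZ] showed that any finite number of rays can be trapped aperiodically.

### New results

**Theorem A.** *Let $M$ be a flat surface or a room, let $p$ be any point of $M$, and let $L\subset M$ be a compact connected set with more than one point. Then almost every ray from $p$ meets $L$. Consequently:*

1. *every point of $M$ is illuminated from some point of $L$;*
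2. *for every $p$, almost every ray from $p$ is dense in $M$;*
3. *for every $p$, the dark set $D(p)$ is totally disconnected and nowhere dense.*

**Corollary B.** *Take finitely many two-sided segment mirrors in the plane, and a source $p$ in the unbounded component of their complement. Then almost every ray from $p$ escapes to infinity after finitely many reflections. In particular, the O'Rourke–Petrovici conjecture holds.*

**Theorem C.** *For every flat surface or room $M$, the set $D=\{(p,q):q\in D(p)\}\subset M\times M$ has Hausdorff dimension at most $2$. Consequently $\dim_H D(p)=0$ for almost every $p$, and*
$$\dim_H\{p:\dim_H D(p)\ge d\}\le 2-d\qquad(0<d\le 2).$$

The bound 2 is attained by the staircase surfaces of [HST], on which every regular point has a dark partner.

I do not prove that $D(p)$ is finite, nor that some single point lights the whole room, which is Klee's question. That $D(p)$ has zero area is proved only for $p$ outside a set of Hausdorff dimension zero.

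### Method and credit

The analytic tool is an energy identity for angular Fourier modes. Such identities go back to Guillemin and Kazhdan [GK]. On flat cone surfaces they were developed by Forni and Moll [FM] and in [OAI]. Lemma 2.1(a) is a bilinear form of an estimate in [OAI], and the smoothing argument in Lemma 5.1 is adapted from that paper. Both are proved in full here.

To reach a single source $p$, we cut the surface along a target segment $\sigma$ and remove $\varepsilon$-balls around $p$ and the vertices. On what remains we build a flow-invariant function whose angular mean is small on $\sigma$. If a positive measure of rays from $p$ miss $\sigma$, this mean is bounded below on average near $p$. Its Dirichlet energy is then at least a constant times $1/k$, where $\varepsilon=2^{-k}$.

On the other hand, we bound the energy by a constant times a geometric quantity $e_k$, and show that $\sum e_k/\log k<\infty$. This is a contradiction because $\sum 1/(k\log k)=\infty$.

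## 2. The energy identity

In a flat chart, write a unit vector as $(z,\theta)$. Give the unit tangent bundle $SM^\circ$ the measure $dA\,d\theta/2\pi$. Differentiation along a vector, and perpendicular to it, are given by
$$X=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad Y=i(e^{i\theta}\partial-e^{-i\theta}\bar\partial).$$
If $f=\sum f_ne^{in\theta}$, then
$$(Xf)_n=\partial f_{n-1}+\bar\partial f_{n+1},\qquad (Yf)_n=i(\partial f_{n-1}-\bar\partial f_{n+1}).\tag{2.1}$$
A change of chart multiplies $f_n$ by a constant of modulus one. So the angular mean $f_0$ is a function on $M^\circ$, and expressions such as $\bar f_n\,dg_n$ are globally defined.

**Lemma 2.1.** *Let $w$ and $f$ be real.*

*(a) Suppose $w$ is supported over a compact set $K\subset M^\circ$. Suppose $w$, $f$ and their $X$- and $Y$-derivatives are square integrable over a neighbourhood of $K$. Then, with $L^2$ norms taken over $K$,*
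$$\Big|\int\nabla w_0\cdot\nabla f_0\Big|\le 2\big(\|Xw\|\,\|Yf\|+\|Yw\|\,\|Xf\|\big).$$

*(b) Let $\Omega$ be a compact oriented flat surface with Lipschitz boundary and no cone points. Let $f$ be bounded and measurable on $S\Omega$, uniformly Lipschitz in $z$ for fixed $\theta$, and satisfy $Xf=0$. Then*
$$\int_\Omega|\nabla f_0|^2=2i\sum_{n=2,4,\dots}\oint_{\partial\Omega}\bar f_n\,df_n .$$

*Proof.* (a) By Stokes' theorem,
$$I_n:=\int\partial w_n\,\overline{\partial f_n}=\int\bar\partial w_n\,\overline{\bar\partial f_n}.$$
Hence (2.1) gives
$$|I_{n-1}-I_{n+1}|\le\tfrac12\int\big(|(Xw)_n||(Yf)_n|+|(Yw)_n||(Xf)_n|\big).$$
By Parseval's identity, $I_n\to0$. Sum over odd $n\geq1$, apply Cauchy–Schwarz, and use $\int\nabla w_0\cdot\nabla f_0=4\operatorname{Re}I_0$.

(b) By (2.1), $\|\partial f_{n-2}\|=\|\bar\partial f_n\|$. Stokes' theorem then gives
$$\|\partial f_{n-2}\|^2-\|\partial f_n\|^2=\|\bar\partial f_n\|^2-\|\partial f_n\|^2=\frac i2\oint_{\partial\Omega}\bar f_n\,df_n .$$
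Sum over $n=2,4,\dots$, using $\|\partial f_n\|\to0$ and $|\nabla f_0|^2=4|\partial f_0|^2$. ∎

## 3. Rays from the vertices

### 3.1. Reduction to a segment

A geodesic *crosses* a segment if it meets its interior transversally.

**Proposition 3.1.** *Let $p$ be a point of a flat surface, and let $\sigma$ be a segment of length $\lambda>0$. Suppose the disc of radius $4\lambda$ about the midpoint of $\sigma$ is an embedded Euclidean disc containing neither $p$ nor a vertex. Then almost every ray from $p$ crosses $\sigma$.*

*Proof of Theorem A from Proposition 3.1.* By doubling, it suffices to treat flat surfaces. The continuum $L$ contains nondegenerate subcontinua $L'$ in arbitrarily small discs about a point of $L\setminus(\Sigma\cup\{p\})$. Take a small such $L'$, and let $\sigma$ join two of its points. A ray crossing $\sigma$ contains a chord of the disc that separates these two points, so it meets $L'$. This proves the main assertion.

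Statement 1 follows by reversing rays. Statement 2 follows by taking a segment in each set of a countable base. For statement 3, note that the lit points of $M^\circ\setminus\{p\}$ form an open set. So $D(p)\cup\Sigma\cup\{p\}$ is compact. By the argument above it contains no nondegenerate continuum, and statement 3 follows. ∎

*Proof of Corollary B.* Enclose the mirrors and $p$ in a large square. Let the room be the component of $p$ in the open square minus the mirrors. It contains a segment $L$ outside the convex hull of $p$ and the mirrors. Almost every ray from $p$ meets $L$, and so leaves this hull. Without the square, a ray that leaves the hull goes straight to infinity. Finally, finitely many disjoint segments have connected complement. ∎

### 3.2. Notation

Sections 3 and 4 prove Proposition 3.1. Constants $C$ may depend on $M$, $p$ and $\sigma$.

Call the endpoints of $\sigma$ the *tips*. Add $p$ and the tips to $\Sigma$; this affects only countably many rays from $p$. Fix $r_0<\lambda/10$ such that the balls $B(a,4r_0)$, $a\in\Sigma$, are disjoint Euclidean cones.

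**Directions.** Let $\Xi_a$ be the circle of directions at $a\in\Sigma$. Its length is the cone angle $\alpha_a$. Put $\Xi=\bigsqcup\Xi_a$, with Lebesgue measure $|\cdot|$. Let $\gamma_\xi$ be the ray in direction $\xi$, and put $R\xi=\xi+\pi$.

**Visits.** Let $U$ be the disc of radius $2\lambda$ about the midpoint of $\sigma$. A *visit* of a geodesic is a maximal subsegment in $U$. A chord of $U$ crosses $\sigma$ exactly when it separates the tips.

**Encounters.** An *encounter* of a geodesic is a point where its distance to $\Sigma$ has a local minimum $b\in(0,r_0)$. We call $b$ its *distance*. The vertex $a$ concerned lies on the left or on the right of the geodesic.

If the encounter has polar angle $\xi+\pi/2$ about $a$, we call $\xi$ its *type*. The two halves of the geodesic then run parallel to $\gamma_\xi$ and $\gamma_{R\xi}$. For an oriented geodesic, the one of $\xi,R\xi$ that points back along the incoming half is the *backward direction* of the encounter.

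**Clearance.** If $\gamma_\xi$ crosses $\sigma$, its *range* is the part of the ray up to the end of the first visit in which it does so. Define
$$c(\xi)=\min\{r_0,\ \text{distances of the encounters in the range of }\gamma_\xi\}.$$
If $\gamma_\xi$ never crosses $\sigma$, put $c(\xi)=0$. The set $\{c>0\}$ is open, and $c$ is continuous on it. We must show that $c>0$ almost everywhere on $\Xi_p$.

**Paths.** Let $\mathcal S$ be the set of unit vectors that cross $\sigma$. The *path* of $v\in\mathcal S$ is the geodesic through $v$, from the beginning of the visit containing $v$ to the end of the next visit in which it crosses $\sigma$. The path is *complete* if there is such a visit; otherwise it is continued as far as it exists.

We use two elementary facts throughout.

*Displacement.* Suppose all encounters on one side of a segment have distance greater than $\rho$, where $\rho<r_0$. Then the segment can be pushed parallel to itself, towards that side, by any amount up to $\rho$. It sweeps out an immersed flat strip containing no vertex. Distances to $\Sigma$ change by at most the displacement. Since no tip is swept over, the visits in which $\sigma$ is crossed do not change.

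*Flux.* The geodesic flow preserves the flux measure on cross-sections. On $\mathcal S$ this measure is $d\mu=|\sin\theta|\,dx\,d\theta$, with $\theta$ measured from $\sigma$. On encounters with the vertex on a given side it is $d\xi\,db$. By Poincaré recurrence, $\mu$-almost every path is complete.

### 3.3. Two estimates

**Lemma 3.2.** *Let $0<\rho<r_0$ and let $F\subset\Xi$ be measurable. Consider the paths whose first encounter of distance at most $\rho$ occurs after the initial visit and has backward direction in $F$. Their $\mu$-measure is at most*
$$2\int_F\min(c,\rho)\,d\xi .$$

*Proof.* Let this encounter have distance $b$ and backward direction $\xi$. Together with the side, these determine the path. The ray $\gamma_\xi$ runs at distance $b$ from the earlier part of the path, all of whose encounters have distance greater than $\rho$. So $\gamma_\xi$ first crosses $\sigma$ in the initial visit of the path, and $c(\xi)\ge\rho-b$. For given $\xi$ and side, $b$ therefore lies in an interval of length $\min(c(\xi),\rho)$. ∎

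Let $G(\rho)$ be the set of $\xi$ with $c(\xi)>0$ such that, on at least one side of $\gamma_\xi$, all encounters in the range have distance greater than $\rho$. Such a ray rarely has a much closer encounter on its other side.

**Lemma 3.3.** *For all sufficiently small $\rho,\delta>0$,*
$$|\{\xi\in G(\rho):c(\xi)\le\delta\rho\}|\le C\big(\delta\log(1/\rho)+\rho/\delta\big).$$

*Proof.* By symmetry, consider only rays whose strip of width $\rho$ is on the right. Let $\ell(\xi)\ge r_0$ be the time of the first encounter of distance at most $\delta\rho$. This encounter lies in the range.

First suppose $\ell(\xi)>T$. Push $\gamma_\xi((0,T))$ to the right by $b\in(0,\delta\rho/2)$. The resulting segment starts at an encounter of distance $b$, and has no further encounter of distance less than $\delta\rho/2$. Its tangent vectors therefore determine $\xi$, $b$ and the time parameter. Since $SM^\circ$ has finite volume,
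$$|\{\ell>T\}|\le C/(\delta\rho T).$$
For $T=\rho^{-2}$ this is $C\rho/\delta$.

It now suffices to prove $|\{T\le\ell<2T\}|\le C\delta$ for each $T\geq r_0$. Let $\xi,\xi'$ belong to this set, at the same vertex, with $\xi'$ to the right of $\xi$ by an angle $\varphi$. We claim that
$$4\delta\rho/T<\varphi<\rho/(4T)\tag{3.1}$$
is impossible.

Assume (3.1). The ray $\gamma_{\xi'}$ stays in the right-hand strip of $\gamma_\xi$ until time $2T$ or the end of the range of $\gamma_\xi$, whichever comes first. If it reaches the end of that range, it has crossed $\sigma$ in the same visit, so its own range has ended too. In either case, the encounter at time $\ell(\xi')$ takes place inside the strip. Its offset from $\gamma_\xi$ is $\ell(\xi')\sin\varphi\in(2\delta\rho,\rho/2)$. The vertex encountered is within $\delta\rho$ of this point, so it lies in the strip. This contradiction proves the claim.

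Thus the part of our set in any open arc of length $\rho/(4T)$ has diameter at most $4\delta\rho/T$. Covering $\Xi$ by such arcs gives the bound $C\delta$. ∎

### 3.4. Summability over scales

Let $\varepsilon=2^{-k}$, with $k\ge k_0$ and $k_0$ large. Call $\xi$ *clear* if $c(\xi)>10\varepsilon$, and *blocked* otherwise. Define
$$\begin{aligned}
m_k&=|\{\xi:\text{exactly one of }\xi,R\xi\text{ is clear}\}|,\\
t_k&=|\{\text{blocked directions at the two tips}\}|,\\
j_k&=\varepsilon^{-1}\int_{\{c\le30\varepsilon\}}c\,d\xi,
\end{aligned}$$
and put $e_k=m_k+t_k+j_k$. This sequence is bounded.

**Proposition 3.4.** *We have $\sum_{k\ge k_0}e_k/\log k<\infty$. In particular, $\liminf_k k\,e_k=0$.*

*Proof.* For each $c>0$ we have $\sum_k2^kc\,\mathbf 1[2^kc\le30]\le60$. Hence $\sum j_k<\infty$.

Put $r=10\varepsilon$ and $\rho=r/2$. Take $\xi\in\Xi_a$ and a side of $\gamma_\xi$. For $0<b\le2r$, let $g_b$ be the oriented geodesic that encounters $a$ at distance $b$ and then runs parallel to $\gamma_\xi$ on that side.

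Call $\xi$ *fed* on that side if, for every such $b$, this encounter lies on a path along $g_b$ that has no other encounter of distance at most $2r$ before it or in the initial visit. This holds in the following two cases, and in what follows we consider only these.

* The vertex $a$ is not a tip, and the direction $R^{\pm1}\xi$ on that side has $c>4r$. Here we displace the ray in that direction.
* The vertex $a$ is a tip, and $\xi$ makes an angle $\varphi$ with $\sigma$ such that $\lambda|\sin\varphi|>4r$. On the side of the other tip, $g_b$ crosses $\sigma$ during the visit in which it encounters $a$. We take this as the initial visit.

Let $F_k$ be the set of blocked directions fed in one of these ways. Then
$$m_k+t_k\le C\big(|F_k|+|\{r<c\le4r\}|+\varepsilon\big).$$
The last two terms are summable in $k$. To bound $|F_k|$, we fix one of the two sides and split $F_k$ into two parts.

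*First part.* Let $F'$ consist of those $\xi$ for which the path along $g_b$ has an encounter of distance at most $\rho$, for almost every $b\in(r,2r)$.

Such a path determines $(\xi,b)$, through its first encounter of distance at most $2r$. So these paths have total measure $r|F'|$. The first encounter of distance at most $\rho$ comes after the encounter with $a$ and after the initial visit. Its backward ray passes $a$, within its range, at distance at most $2r+\rho<3r$. Lemma 3.2 with $F=\{c\le3r\}$ now gives
$$|F'|\le Cj_k.$$

*Second part.* For almost every remaining $\xi$, there is $b_0\in(r,2r)$ such that the path along $g_{b_0}$ is complete and all its encounters have distance greater than $\rho$. Push this path towards $\gamma_\xi$ until it first meets $\Sigma$. This happens at an offset $x\in[0,b_0-\rho)$. Put
$$H_k=\{\eta\in G(\rho):c(\eta)\le2r\}.$$

If $x=0$, then, apart from countably many $\xi$, the ray $\gamma_\xi$ crosses $\sigma$ and has the swept strip on one side. Since $\xi$ is blocked, $\xi\in H_k$.

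If $x>0$, let $\eta$ be the direction pointing back along $g_x$ from the first vertex on the displaced path. The ray $\gamma_\eta$ passes $a$ at distance $x$, crosses $\sigma$, and has the swept strip on one side. So $\eta\in H_k$. Moreover $\xi=\Phi(\eta)$, where $\Phi(\eta)$ is the backward direction of the last encounter of distance at most $2r$ in the range of $\gamma_\eta$.

The map $\Phi$ is given on countably many measurable pieces by parallel transport, which is an isometry of directions. So it does not increase measure. Altogether,
$$|F_k|\le C(j_k+|H_k|).$$

Now apply Lemma 3.3 with $\delta=k^{-3}$:
$$|H_k|\le|\{5k^{-3}2^{-k}<c\le20\cdot2^{-k}\}|+C(k^{-2}+k^32^{-k}).$$
Suppose a given $\xi$ belongs to the set on the right for the first time at $k=k_1$. Then it can belong to it only for $k_1\le k\le k_1+2+3\log_2k_1$. The sum of $1/\log k$ over these $k$ is bounded independently of $\xi$. Integrating over $\Xi$ gives $\sum|H_k|/\log k<\infty$.

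The last assertion follows because $\sum1/(k\log k)$ diverges. ∎

## 4. An invariant function of small energy

Keep $\varepsilon=2^{-k}$. Let $\Omega$ be obtained from $M$ by removing the open balls $B(a,\varepsilon)$, $a\in\Sigma$, and cutting along $\sigma$. Its boundary consists of one circle for each vertex other than the tips, and one more closed curve $\Gamma\subset U$. The curve $\Gamma$ is made of the two circles about the tips and the two sides of the cut.

A nonradial unit vector $v$ based on $\partial B(a,\varepsilon)$ lies on a geodesic that encounters $a$. Let $\xi(v)$ be the type of this encounter. By rotational symmetry, $\xi(v)$ is uniformly distributed on $\Xi_a$.

**Lemma 4.1.** *There is a measurable $f:S\Omega\to[0,1]$ with $f(-v)=f(v)$ and $Xf=0$, which is locally $\varepsilon^{-1}$-Lipschitz in $z$ for fixed $\theta$, and which has the following properties.*

1. *On $\partial B(a,\varepsilon)$, we have $f(v)=0$ if $\xi(v)$ and $R\xi(v)$ are both clear, and $f(v)=1$ if both are blocked.*
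2. *On the circle about a tip, $f$ depends only on $\theta$. It is $0$ if the directions $\theta$ and $\theta+\pi$ at that tip are both clear, and $1$ otherwise.*
3. *The vectors leaving the cut at which $f>0$ have $\mu$-measure at most $C\varepsilon e_k$.*

*Proof.* We take $f=1-u$, where $u$ is the supremum of functions of two kinds.

*First kind.* Suppose $v$ lies between the two crossings of a complete path. Let $d$ be the minimum of $r_0$ and the distances of the encounters of that path. Put
$$u^*(v)=\min\{1,(d/\varepsilon-1)_+\}.$$
For all other $v$, put $u^*(v)=0$.

This function is constant along geodesics in $\Omega$. If $u^*(v)>0$, a parallel displacement by $y$ decreases it by at most $|y|/\varepsilon$. Hence $u^*$ is $\varepsilon^{-1}$-Lipschitz in $z$.

*Second kind.* Call $\xi\in\Xi_a$ *good* if $\xi$ and $R\xi$ are both clear. For good $\xi$, use planar coordinates $(s,b)$ with $a$ at the origin, $\gamma_\xi$ along the positive $s$-axis, and $\gamma_{R\xi}$ along the negative $s$-axis. The upper half-plane represents the sector from $\xi$ to $\xi+\pi$. The region
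$$-\varepsilon<b<4\varepsilon,\qquad s^2+b^2>\varepsilon^2$$
is simply connected. It maps locally isometrically into $M^\circ$, as far as the ends of the ranges of the two rays. Truncate it at both ends along $\sigma$, in the visits where these rays first cross $\sigma$, and call the result $\Pi_\xi$. Points of $\Pi_\xi$ at distance more than $6\varepsilon$ from the origin map to points at distance at least $6\varepsilon$ from $\Sigma$.

Let $\beta$ be the continuous function that equals $1$ on $[0,3\varepsilon]$, vanishes outside $(-\varepsilon,4\varepsilon)$, and is linear on the two remaining intervals. Let $u^\xi(v)$ be the supremum of $\beta(b)$ over all representations of $v$ as the image of $\pm\partial_s$ at a point $(s,b)\in\Pi_\xi$. If there is none, put $u^\xi(v)=0$.

To check regularity, take a small Euclidean disc in the interior of $\Omega$, and lift one of its points to $\Pi_\xi$. Then the whole part of the disc with $-\varepsilon<b<4\varepsilon$ lifts to $\Pi_\xi$, because the disc meets neither $\sigma$ nor the removed balls. So on this disc, for fixed $\theta$, the function $u^\xi$ is a supremum of functions $\beta(b)$, where $b$ is a Euclidean coordinate perpendicular to $\theta$. It is therefore constant along geodesics and $\varepsilon^{-1}$-Lipschitz in $z$.

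Put
$$u=\max\Big(u^*,\ \sup_{\xi\text{ good}}u^\xi\Big).$$
This function has the same invariance and Lipschitz bound, and it is even in $v$. Since being good is an open condition, $u$ is lower semicontinuous over the interior of $\Omega$, hence measurable. Extend it to $\partial\Omega$ by continuity in $z$.

*Properties 1 and 2.* On $\partial B(a,\varepsilon)$ we have $u^*=0$. If $\xi(v)$ is good, then $u(v)=1$. Conversely, $u^\eta(v)>0$ forces $\eta$ to be one of $R^{-1}\xi(v),\xi(v),R\xi(v)$. If $\xi(v)$ and $R\xi(v)$ are both blocked, none of these is good. This proves property 1. At a tip, $R^2$ is the identity, so these three directions are either all good or all not good. This proves property 2.

*Property 3.* Let $v$ leave the cut along a complete path, with $f(v)>0$. Then $u^*(v)<1$, so the path has an encounter of distance at most $2\varepsilon$. Let $\xi$ be the type of the first one.

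If $\xi$ were good, the part of the path between its two crossings would lift to a horizontal segment of $\Pi_\xi$ with $0<b\le2\varepsilon$. This would give $f(v)=0$. So $\xi$ is not good.

If the encounter is in the initial visit, it is with a tip. Such paths have measure at most $C\varepsilon t_k$. Otherwise, its backward direction $\eta$ is either blocked, or is clear with one of $R^{\pm1}\eta$ blocked. By Lemma 3.2 with $\rho=2\varepsilon$, these paths have measure at most $C\varepsilon(j_k+m_k)$. ∎

**Lemma 4.2.** *For large $k$, we have $\int_\Omega|\nabla f_0|^2\le Ce_k$.*

*Proof.* Apply Lemma 2.1(b), and estimate each boundary component separately. Let $s$ denote arclength on the boundary.

*The circle about a vertex $a$ that is not a tip.* We first find an $R$-invariant function $h:\Xi_a\to\{0,1\}$ such that $g(v)=h(\xi(v))$ satisfies
$$(ds\,d\theta)\{f\ne g\}\le C\varepsilon m_k.\tag{4.1}$$
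There are three cases, and each uses property 1.

* If $\alpha_a/\pi$ is rational, then $R$ has finite order $q$ on $\Xi_a$. Let $h=1$ exactly on the orbits that contain a blocked direction. Then $f\ne g$ only if the orbit of $\xi(v)$ contains both clear and blocked directions. Such orbits have total measure at most $qm_k$.
* If $\alpha_a/\pi$ is irrational and $c\equiv0$ on $\Xi_a$, take $h=1$. Then $f=g$.
* Otherwise $R$ is a minimal rotation, and $c\ge c_0>0$ on some arc of $\Xi_a$. Every orbit enters this arc within $N$ steps, where $N$ does not depend on $k$. Once $10\varepsilon<c_0$, every blocked direction is within $N$ steps of a change from blocked to clear. So the blocked directions at $a$ have measure at most $Nm_k$, and we take $h=0$.

Since $h$ is $R$-invariant, $g$ depends only on $\theta$ in any flat chart. So each $g_n$ is locally constant, and $\bar g_n\,df_n=d(\bar g_nf_n)$ is exact. We may therefore replace $f$ by $f-g$ in the boundary term.

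By Cauchy–Schwarz and Parseval, this term is at most $2\|f-g\|\,\|\partial_s(f-g)\|$. We have $|f-g|\le1$ and $|\partial_s(f-g)|\le\varepsilon^{-1}$. The derivative vanishes almost everywhere on $\{f=g\}$. By (4.1), the contribution of the circle is at most $Cm_k$.

*The curve $\Gamma$.* On $U$ the angle $\theta$ is a global coordinate. Expand
$$f(s,\theta)=\sum_l\hat f(l,\theta)e^{2\pi ils/|\Gamma|}.$$
Parseval's identity in both variables, followed by Cauchy–Schwarz in $l$ for each fixed $\theta$, gives
$$\begin{aligned}
\Big|\sum_{n=2,4,\dots}\oint_\Gamma\bar f_n\,df_n\Big|
&\le\int_0^{2\pi}\sum_l|l|\,|\hat f(l,\theta)|^2\,d\theta\\
&\le\int_0^{2\pi}\|f(\cdot,\theta)\|_{L^2(\Gamma)}\|\partial_sf(\cdot,\theta)\|_{L^2(\Gamma)}\frac{d\theta}{2\pi}.
\end{aligned}$$
Since $Xf=0$, we have $|\partial_sf|\le|\sin\theta|/\varepsilon$ along the cut. On the two circles $\partial_sf=0$, by property 2. So the last integral is at most
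$$\frac1{2\pi\varepsilon}\iint_{\{f>0\}}|\sin\theta|\,ds\,d\theta .$$
The circles contribute at most $Ct_k$, by property 2. The cut contributes at most $Ce_k$, by property 3 and the evenness of $f$. ∎

*Proof of Proposition 3.1.* Let $\kappa=|\{\xi\in\Xi_p:c(\xi)=0\}|$. Let $A(r)$ be the mean of $f_0$ on $\partial B(p,r)$. Directions with $c=0$ are blocked, so property 1 gives
$$A(\varepsilon)\ge(\kappa-m_k)/\alpha_p.$$

Let $A_\sigma$ be the mean of $f_0$ on one side of the middle third of $\sigma$. Split the directions according to whether $|\sin\theta|\le\sqrt\varepsilon$. Property 3 and evenness then give $A_\sigma\le C\sqrt\varepsilon$.

Cauchy–Schwarz in polar coordinates about $p$ gives
$$|A(\varepsilon)-A(r_0)|^2\le\alpha_p^{-1}\log(r_0/\varepsilon)\int_\Omega|\nabla f_0|^2.$$
The surface with the $r_0$-balls removed, cut along $\sigma$, is a fixed connected Lipschitz domain. The Poincaré and trace inequalities on it give
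$$|A(r_0)-A_\sigma|^2\le C\int_\Omega|\nabla f_0|^2.$$
Combining these estimates with Lemma 4.2, we obtain
$$\kappa\le m_k+C\,2^{-k/2}+C\sqrt{k\,e_k}.$$
By Proposition 3.4, the right side tends to zero along a subsequence. Hence $\kappa=0$. ∎

This completes the proofs of Theorem A and Corollary B.

## 5. The dimension of the set of dark pairs

This section is independent of Sections 3 and 4. By doubling, we may assume that $M$ is a flat surface, and we normalize its area to 1. We construct kernels on $M\times M$ that vanish near the dark pairs and converge weakly to a positive constant, locally in $H^s$ for every $s<1$.

### 5.1. Averaging over thin ellipses

Let $T\ge1$, $v\in SM^\circ$ and $\zeta\in\mathbb R^2$. Follow the geodesic with initial velocity $T\zeta_1v+T^{-1}\zeta_2v^\perp$ for unit time. If it stays in $M^\circ$, let $\tau_\zeta v$ be the parallel transport of $v$ along it. In charts, $\tau_\zeta$ is a translation for each fixed $\theta$. So it preserves measure on its domain, and its inverse is $\tau_{-\zeta}$.

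Let $\varrho(v)$ be the least $|\zeta|$ for which $\tau_\zeta v$ is undefined. The base points of $\tau_\zeta v$, for $|\zeta|<\varrho(v)$, fill an immersed flat ellipse in $M^\circ$. Also $\varrho(\tau_\zeta v)\ge\varrho(v)-|\zeta|$.

Suppose $\varrho(v)\le3\delta$. Then $v$ is determined by a direction $\xi\in\Xi$, a distance $s$ along $\gamma_\xi$, and the angle $\omega$ between $v$ and that ray. Here $(s,\omega)$ are polar coordinates of a point in an ellipse of area $9\pi\delta^2$. The volume element is $s\,ds\,d\omega\,d\xi/2\pi$. So these vectors have measure at most $\frac92|\Xi|\delta^2$. Fix $\delta>0$ so that
$$E_T=\{\varrho>3\delta\}$$
has measure at least $1/2$ for every $T$.

Take a smooth even function $\psi\ge0$ of integral 1, supported in $|\zeta|<\delta$. For $h\in L^2(SM^\circ)$, put
$$W_Th(v)=\int\psi(\zeta)\,(\mathbf 1_{E_T}h)(\tau_\zeta v)\,d\zeta,\qquad B_Th=(W_Th)_0.$$
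The integrand is taken to be zero where it is undefined.

The function $W_Th$ vanishes unless $\varrho>2\delta$. It is therefore supported over the compact set
$$K_T=\{\operatorname{dist}(\cdot,\Sigma)\ge2\delta/T\}.$$
Where $\varrho>\delta$, it is an ordinary convolution in $\zeta$. Differentiating $\psi$ and using Minkowski's inequality gives
$$\|W_Th\|\le\|h\|,\qquad\|XW_Th\|\le CT^{-1}\|h\|,\qquad\|YW_Th\|\le CT\|h\|.$$
Lemma 2.1(a) now gives, uniformly in $T$,
$$\|B_Th\|_{H^1(M^\circ)}\le C\|h\|.\tag{5.1}$$

**Lemma 5.1.** *If $h_T$ is bounded in $L^2$, then every weak limit of $B_Th_T$ as $T\to\infty$ is constant.*

*Proof.* We may assume that $h_T$ is real. Pass to a subsequence along which $w_T=W_Th_T$ converges weakly to some $f\in L^2$. Then $Xf=0$. By (5.1), $(w_T)_0\to f_0$ weakly in $H^1$.

Let $S_T$ be convolution in $z$, at fixed $\theta$, with a radial mollifier of radius $\delta/T$. It is defined near $K_T$, and commutes with $X$, with $Y$, and with angular averaging. Over $K_T$ we have
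$$\|YS_Tf\|=o(T).$$
Indeed, the operators $T^{-1}YS_T$ are uniformly bounded on $L^2$, and they tend to zero on the dense set of smooth compactly supported functions.

Since $XS_Tf=0$, Lemma 2.1(a) gives
$$\Big|\int\nabla(w_T)_0\cdot\nabla S_Tf_0\Big|\le2\|Xw_T\|\,\|YS_Tf\|\longrightarrow0.$$
But $\mathbf 1_{K_T}\nabla S_Tf_0\to\nabla f_0$ strongly in $L^2$. So the left side tends to $\int|\nabla f_0|^2$, and $f_0$ is constant. ∎

### 5.2. The kernels

Define the symmetric bilinear form
$$Q_T(\phi,\phi')=\int B_T^*\phi\cdot B_T^*\phi'.$$
Regarding $\phi$ as a function on $SM^\circ$, we have
$$B_T^*\phi(v)=\mathbf 1_{E_T}(v)\int\psi(\zeta)\phi(\tau_\zeta v)\,d\zeta.$$
In particular, $Q_T(1,1)$ is the measure of $E_T$. Pass to a sequence $T\to\infty$ along which it tends to some $c_*\ge1/2$.

By Lemma 5.1, $Q_T(\phi,\phi')=\int(B_TB_T^*\phi)\phi'$ tends to zero whenever $\int\phi'=0$. By symmetry, for all $\phi,\phi'\in L^2(M)$,
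$$Q_T(\phi,\phi')\longrightarrow c_*\int\phi\int\phi'.\tag{5.2}$$

**Lemma 5.2.** *Let $(p,q)\in D$ with $p,q\in M^\circ$. If $\phi$ and $\phi'$ are supported in $B(p,\delta/T)$ and $B(q,\delta/T)$ respectively, then $Q_T(\phi,\phi')=0$.*

*Proof.* Suppose $B_T^*\phi(v)$ and $B_T^*\phi'(v)$ are both nonzero. Then $\varrho(v)>3\delta$, and the ellipse $|\zeta|<\delta$ at $v$ comes within $\delta/T$ of both $p$ and $q$. So the ellipse $|\zeta|<2\delta$ contains preimages of both points. The segment between these preimages maps to a geodesic from $p$ to $q$, a contradiction. ∎

*Proof of Theorem C.* Suppose $\dim_HD>2$. Pairs involving a vertex form a set of dimension 2. So there are flat open squares $V,V'\subset M^\circ$ such that the Borel set $D\cap(V\times V')$ has dimension greater than 2. Identify opposite sides of each square, so that $V\times V'$ lies in a four-dimensional torus.

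By Frostman's lemma, this set carries a compactly supported probability measure $\nu$ with
$$\iint|x-y|^{-t}\,d\nu(x)\,d\nu(y)<\infty$$
for some $t\in(2,4)$. By the Fourier formula for this energy [Ma, Chapters 2–3], $\nu\in H^{-s}$, where $s=(4-t)/2<1$.

Choose cutoffs $\chi\in C_c^\infty(V)$ and $\chi'\in C_c^\infty(V')$ with $\chi\otimes\chi'=1$ on the support of $\nu$. Let $\mathcal K_T$ be the distribution kernel, on the torus, of the form
$$(\phi,\phi')\mapsto Q_T(\chi\phi,\chi'\phi').$$

We claim that $\mathcal K_T$ is bounded in $H^s$. For $N=1,2,4,\dots$, put
$$\Lambda_N=\{n\in\mathbb Z^2:N\le1+|n|<2N\}.$$
By (5.1) and duality, $\|B_T^*(\chi\phi)\|\le CN^{-1}\|\phi\|$ when $\phi$ has Fourier support in $\Lambda_N$. The same holds for $\chi'$.

The Fourier coefficients of $\mathcal K_T$ indexed by $\Lambda_N\times\Lambda_{N'}$ therefore form a matrix of operator norm at most $C/(NN')$. Its rank is at most $C\min(N,N')^2$. Hence
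$$\sum_{\Lambda_N\times\Lambda_{N'}}|\widehat{\mathcal K}_T|^2\le C\max(N,N')^{-2}.$$
Since $s<1$, summing over dyadic $N,N'$ gives
$$\|\mathcal K_T\|_{H^s}^2\le C\sum_{N,N'}\max(N,N')^{2s-2}<\infty,$$
uniformly in $T$. This proves the claim.

By (5.2), it follows that $\mathcal K_T\to c_*\,\chi\otimes\chi'$ weakly in $H^s$. So $\langle\mathcal K_T,\nu\rangle\to c_*>0$. But by Lemma 5.2, each $\mathcal K_T$ vanishes on a neighbourhood of the support of $\nu$, so $\langle\mathcal K_T,\nu\rangle=0$. This contradiction shows that $\dim_HD\le2$.

For the remaining assertions we use Eilenberg's inequality [F, 2.10.25]: if $\mathcal H^{a+b}(D)=0$, then $\mathcal H^b(D(p))=0$ for $\mathcal H^a$-almost every $p$. Taking $a=2$ and $b\downarrow0$ gives $\dim_HD(p)=0$ for almost every $p$. Taking $b\uparrow d$ and any $a>2-b$ gives the last inequality of the theorem. ∎

## References

[dWT] J. C. F. de Winter and G. W. Tokarsky, *Unilluminable rooms: minimal examples, classifications and exceptions*, arXiv:2611.13226.

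[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FM] G. Forni and N. Moll, *Cohomological equation for geodesic flows on flat surfaces*, arXiv:2510.18128.

[GK] V. Guillemin and D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980), 301–312.

[HST] P. Hubert, M. Schmoll and S. Troubetzkoy, *Modular fibers and illumination problems*, Int. Math. Res. Not. (2008); arXiv:math/0602394.

[K] V. Klee, *Is every polygonal region illuminable from some point?*, Amer. Math. Monthly 76 (1969), 180.

[KMS] S. Kerckhoff, H. Masur and J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986), 293–311.

[LMW] S. Lelièvre, T. Monteil and B. Weiss, *Everything is illuminated*, Geom. Topol. 20 (2016), 1737–1762.

[Ma] P. Mattila, *Fourier Analysis and Hausdorff Dimension*, Cambridge University Press, 2015.

[Mi] D. Milovich, *Trapping light with mirrors*, MIT Undergrad. J. Math. 6 (2004).

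[MSZ] Z. Mitchell, G. Simon and X. Zhao, *Trapping light rays aperiodically with mirrors*, Involve 5 (2012), 9–14.

[OAI] OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint, 25 September 2026, github.com/openai/math.

[OP] J. O'Rourke and O. Petrovici, *Narrowing light rays with mirrors*, Proc. 13th Canadian Conference on Computational Geometry, 2001.

[PP] L. S. Penrose and R. Penrose, *Puzzles for Christmas*, New Scientist 4 (1958), 1580–1581, 1597–1598.

[T] G. W. Tokarsky, *Polygonal rooms not illuminable from every point*, Amer. Math. Monthly 102 (1995), 867–879.

[W] A. Wolecki, *Illumination in rational billiards*, arXiv:1905.09358.
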